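\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Fm}{\mathcal{F}}
\newcommand{\Am}{\mathcal{A}}
\newcommand{\mass}{\mathbf{M}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\MinA}{MinA}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Per}{Per}

\begin{document}
\title[Intrinsic flat limits with no small minimal hypersurfaces]{Intrinsic flat limits of spheres with positive scalar curvature and no small minimal hypersurfaces}
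\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every integral current space of dimension $m\ge3$ without boundary is an intrinsic flat limit of metrics on $\Sp^m$ with positive scalar curvature and $\MinA\to\infty$, where $\MinA$ is the infimal area of a closed minimal hypersurface. The sphere with the restricted Euclidean distance, which has no geodesics, is a volume preserving limit of manifolds with positive scalar curvature and $\MinA$ bounded below exactly when $m\ge4$. In dimension three we disprove the Gromov--Sormani $\MinA$ compactness conjecture. Under its hypotheses volume can be lost, the limit can be disconnected, and even a volume preserving limit need not be a length space.
\end{abstract}
\maketitle

\section{Introduction}

In 2011, Sormani and Wenger defined the intrinsic flat distance $d_\Fm$ between integral current spaces \cite{SW}. Gromov later proposed it as a way to take limits of manifolds with nonnegative scalar curvature \cite{Gr14}. This raises the problem of deciding which spaces occur as such limits.

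Basilio, Kazaras and Sormani \cite{BKS} found a limit with no geodesics: the unit sphere with the restricted Euclidean distance,
\[
\Sp^m_\E=\Big(\Sp^m,\ d_{\E^{m+1}},\ \int_{\Sp^m}\Big).
\]
For $m\geq3$ their manifolds have positive scalar curvature. Sweeney improved the curvature bound \cite[Theorem 8.1]{Sw}, and Krandel and Sweeney obtained a smooth limit with negative scalar curvature \cite{KS}. The manifolds of \cite{BKS,Sw} contain many thin tunnels. Their topology is therefore unbounded, and
\[
\MinA(M)=\inf\{\operatorname{Area}(\Sigma):\ \Sigma\subset M\text{ a closed minimal hypersurface}\}
\]
tends to zero. In \cite{BKS} it is conjectured that in dimension three a lower bound on $\MinA$ forces the limit to be geodesic, and it is asked what happens in higher dimensions. The Gromov--Sormani compactness conjecture \cite[Conjecture 4.1]{So} concerns closed $3$-manifolds with
\begin{equation}\label{E:class}
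\Scal\ge0,\qquad \MinA\ge A_0>0,\qquad \Vol\le V_0,\qquad \diam\le D_0 .
\end{equation}
It predicts, among other things, that a subsequence converges in the volume preserving intrinsic flat sense to a geodesic space. See \cite{PTW} for the rotationally symmetric case.

On a fixed manifold, Lee and Topping \cite{LT} and Kazaras and Xu \cite{KX2} realized conformal metrics as uniform limits of distance functions with positive scalar curvature. Kazaras and Xu also shrank a fixed submanifold of codimension two while keeping $\MinA$ bounded below \cite{KX1,KX2}. These limits are all geodesic spaces. Our first theorem determines all possible limits.

\begin{thm}\label{T:main}
Let $m\ge3$ and let $M_\infty=(X,d,T)$ be an $m$-dimensional integral current space. Then $\partial T=0$ if and only if there are Riemannian metrics $g_j$ on $\Sp^m$ with
\[
\Scal_{g_j}>0,\qquad \MinA(\Sp^m,g_j)\to\infty,\qquad d_\Fm\big((\Sp^m,g_j),M_\infty\big)\to0 .
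\]
If $X$ is bounded, the $g_j$ may be chosen with uniformly bounded diameter.
\end{thm}

The volumes in Theorem \ref{T:main} are not controlled, whereas the convergence in \cite{BKS} is volume preserving. We can say exactly when this feature is compatible with a bound on $\MinA$.

\begin{thm}\label{T:sphere}
If $m\ge4$, there are metrics $g_j$ on $\Sp^m$ which $\Fm$-converge to $\Sp^m_\E$ and satisfy $\diam(g_j)\le 7$,
\[
\Scal_{g_j}\ge m(m-1)-\tfrac1j,\quad \MinA(g_j)\ge \Vol(\Sp^{m-1})-\tfrac1j,\quad \Vol(g_j)\to\Vol(\Sp^m).
\]
In contrast, $\Sp^3_\E$ is not a volume preserving $\Fm$-limit of closed $3$-manifolds with $\Scal\ge-\kappa$ and $\MinA\ge A_0>0$, for any $\kappa$ and $A_0$.
\end{thm}

Nevertheless the three dimensional conjecture fails, and in two independent ways.

\begin{thm}\label{T:three}
There are two sequences of metrics of positive scalar curvature on $\Sp^3$, satisfying \eqref{E:class} uniformly, with the following properties.
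\begin{enumerate}
\item[(a)] The first $\Fm$-converges to a disconnected space, and no subsequence converges in the volume preserving sense.
\item[(b)] The second converges in the volume preserving sense to a precompact space whose completion is not a length space.
\end{enumerate}
\end{thm}

The geodesic property does hold once the limit satisfies an isoperimetric inequality. By Theorem \ref{T:three}(b), this extra hypothesis cannot be dropped.

\begin{thm}\label{T:geodesic}
Let $M_j$ be closed $3$-manifolds with $\Scal\ge-\kappa$ and $\MinA\ge A_0>0$ which converge in the volume preserving sense to a nonzero precompact space $(X,d,T)$. Suppose there is $c>0$ such that
\begin{equation}\label{E:iso}
\mass(\partial S)\ge c\min\{\mass(S),\mass(T-S)\}^{2/3}
\end{equation}
for every integral current $S$ in $\bar X$ with $\mass(S)+\mass(T-S)=\mass(T)$. Then $\bar X$ is a geodesic space.
\end{thm}

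We leave open whether $\Sp^3_\E$ is a limit, with loss of volume, of manifolds satisfying \eqref{E:class}. We also do not determine which spaces in Theorem \ref{T:main} are limits with bounded volume.

As in \cite{BKS,LT}, we build shortcuts between all pairs of points in a fine net. In place of tunnels we use the drawstrings of Lee, Naber and Neumayer \cite{LNN} and of Kazaras and Xu \cite{KX1,KX2}. The form of our drawstring metric is adapted from Kazaras and Xu, as is the idea of paying for it with the curvature of a smoothed cone. The new point, in Theorem \ref{T:draw}, is that the lower bound on $\MinA$ suffers an \emph{arbitrarily small} loss, however many curves are shortened.

It follows that every metric $h\le g$ is a limit of metrics with nearly the same bounds as $g$ [Corollary \ref{C:short}]. Such limits were suggested, using tunnels, in \cite[Open Question 1]{STW}. Taking $g$ round and $h$ of negative scalar curvature answers \cite[Open Question 2]{STW} in the negative. This contrasts with the theorem of Mazurowski and Yao \cite{MY} that, in dimension three, scalar curvature bounds survive volume above distance below convergence. For Gromov--Hausdorff approximation on a fixed manifold without curvature bounds, see \cite{FO}.

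Section \ref{S:draw} constructs the drawstrings. In Section \ref{S:wells} we hide them at the bottom of deep Gromov--Lawson wells \cite{GL}, so that they disappear in the limit. Section \ref{S:conv} proves Theorem \ref{T:main} and the first half of Theorem \ref{T:sphere}. Section \ref{S:three} treats dimension three.

\section{Background}

Unless stated otherwise, manifolds are smooth, closed, connected and oriented, of dimension $m\ge3$. We write $k=m-2$.

\subsection{Review of Integral Current Spaces}
We use the currents of Ambrosio and Kirchheim \cite{AK}. An integral current $T$ in a complete metric space determines an integral current space $\langle T\rangle$, whose points are those of positive lower density. The distance $d_\Fm$ is the infimum of $\mass(A)+\mass(B)$ over all decompositions $T_1-T_2=A+\partial B$, where the two spaces are embedded isometrically in a common complete space. It satisfies the triangle inequality. An $\Fm$-convergent sequence and its limit embed in one complete space in which the currents converge weakly \cite[Theorem 4.2]{SW}. Hence mass is lower semicontinuous, and limits of closed manifolds have no boundary. The convergence is \emph{volume preserving} if the masses converge.

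We write $[M]$ for the current $\int_M$. A smooth map $\Phi:M\to M$ of degree one satisfies $\Phi_\#[M]=[M]$.

Let $T$ be an integral $m$-cycle with bounded support, and let $F_0,F_1$ be $L$-Lipschitz maps into a Banach space. Pushing forward the product current $[0,1]\times T$ of \cite{We} by the linear homotopy gives
\begin{equation}\label{E:homotopy}
F_{1\#}T-F_{0\#}T=\partial B,\qquad \mass(B)\le(m+1)L^m\int\|F_1-F_0\|\,d\|T\| .
\end{equation}

\begin{lem}\label{L:flat}
Let $F$ be a $1$-Lipschitz map from $(M,g)$ to a Banach space $E$. Suppose that $d_g(x,y)\le\|F(x)-F(y)\|+\e$ for all $x,y$ in a nonempty compact set $K\subset M$. Then
\[
d_\Fm\big((M,g),\langle F_\#[M]\rangle\big)\le(m+1)\big(\e\Vol(M)+2\diam(M)\Vol(M\setminus K)\big).
\]
\end{lem}
\begin{proof}
The formula $d(x,z)=\inf_{y\in K}\big(d_g(x,y)+\e+\|F(y)-z\|\big)$, for $x\in M$ and $z\in E$, extends the two given metrics to a metric on $M\sqcup E$. It satisfies $d(x,F(x))\le\e+2d_g(x,K)$. Embed $M\sqcup E$ isometrically in a Banach space, and apply \eqref{E:homotopy} to $F$ and the inclusion of $M$.
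\end{proof}

\subsection{Review of Stationary Varifolds}
Let $\Am(g)$ be the infimum of the masses of nonzero stationary integral $(m-1)$-varifolds in $(M,g)$. Then $\MinA(M,g)\ge\Am(g)$.

We use two results of Allard \cite{Al}. By the monotonicity formula, such a varifold has a definite mass in a ball centered on its support, depending only on the geometry of the ball. By the compactness theorem, a sequence of such varifolds with bounded mass in an open set subconverges there to a stationary integral varifold.

The cone over a stationary integral varifold in the unit sphere has density at least one at its vertex. Hence the round sphere of radius $R$ has $\Am=R^{m-1}\Vol(\Sp^{m-1})$.

\begin{defn}
A metric $g'$ on $M$ is an \emph{$\e$-modification} of $g$ if
\[
\Scal_{g'}\ge\Scal_g-\e,\qquad \Am(g')\ge\Am(g)-\e,\qquad |\mathrm{vol}_{g'}-\mathrm{vol}_g|(M)\le\e .
\]
\end{defn}

\subsection{Tubes about curves}
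A \emph{link} $\Gamma\subset M$ is a finite union of disjoint embedded circles, parametrized by arclength as $\gamma(t)$. Since $m\ge3$, finitely many smooth arcs become disjoint and embedded after a $C^1$-small perturbation. Disjoint embedded arcs are contained in a link.

Let $r=\dist(\cdot,\Gamma)$. For a fixed small $r_*$, the set $\{r\le2r_*\}$ has Fermi coordinates $(t,x)$, with $x\in\R^{k+1}$ and $r=|x|$. In these coordinates
\[
g=dr^2+g_r=g_0+q,\qquad g_0=dt^2+|dx|^2,
\]
where $q$ is smooth and $q=O(r)$. The second fundamental form $A$ of a level set of $r$ has $k$ eigenvalues $1/r+O(1)$ and one eigenvalue $O(1)$. Thus
\begin{equation}\label{E:tube}
H=k/r+O(1),\qquad \Scal_{g_r}=k(k-1)/r^2+O(1/r).
\end{equation}
For any metric $ds^2+g_s$ we have
\begin{equation}\label{E:gauss}
\Scal=\Scal_{g_s}-2\partial_sH-H^2-|A|^2 .
\end{equation}

For small $\delta$, choose a smooth function $\zeta$ with $\zeta=0$ on $[0,2\delta]$, $\zeta(r)=r$ for $r\ge\sqrt\delta$, $\zeta(r)\le r$, and $0\le\zeta'\le1+C\sqrt\delta$. Let $\Phi_\delta:M\to M$ be the radial map which replaces $r$ by $\zeta(r)$. It has degree one, is $(1+o(1))$-Lipschitz, moves points by at most $\sqrt\delta$, and retracts $\{r\le2\delta\}$ onto $\Gamma$.

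General position, applied to a finite net, also gives the following fact.
\begin{itemize}
\item[$(*)$] Given a compact set $K\subset M\setminus\Gamma$ and $\e>0$, there is a neighborhood of $\Gamma$ outside of which any $x,y\in K$ are joined by a curve of length at most $d_g(x,y)+\e$.
\end{itemize}
Finally, fix a smooth cutoff $\eta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and supported in $[0,2)$.

\section{Drawstrings which preserve MinA}\label{S:draw}

\begin{thm}\label{T:draw}
Let $\Gamma$ be a link in $(M,g)$ and let $\lambda:\Gamma\to(0,1]$ be smooth. There are a constant $C$ and, for small $\delta>0$, metrics $g_\delta$ on $M$ such that:
\begin{enumerate}
\item $g_\delta=g$ on $\{r\ge2\delta\}$, and $C^{-1}g\le g_\delta\le Cg$;
\item $g_\delta$ induces $\lambda^2dt^2$ on $\Gamma$, and $g_\delta\ge(1-C\delta)\lambda^2dt^2$ on $\{r\le2\delta\}$;
\item $\Scal_{g_\delta}\ge\Scal_g-C\delta$;
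\item $\liminf_{\delta\to0}\Am(g_\delta)\ge\Am(g)$.
\end{enumerate}
\end{thm}

In the proof, constants depend only on $g$, $\Gamma$ and $\lambda$, and a prime denotes $\partial_r$.

\subsection{Constructing the metric}
Let $\chi$ be a smooth nondecreasing function equal to $0$ on $(-\infty,\frac13]$ and to $1$ on $[\frac23,\infty)$. Put
\[
N=\delta^{-4},\qquad r_1=\delta e^{-N},\qquad r_2=\delta e^{-N/3},\qquad \rho=\sqrt{r^2+r_1^2},
\]
\[
w=\eta(r/\delta)\Big(\delta^7\log\frac{\rho}{r_1}+\delta^2(\rho-r_1)\Big),\qquad
v=-\frac{\log\lambda(t)}{k}\,\chi\Big(\frac1N\log\frac\delta r\Big).
\]
Define $g_\delta=\hat g+q$, where
\[
\hat g=e^{2v}\Big(|dx|^2+\frac{w}{1-w}\,dr^2\Big)+e^{-2kv}dt^2 .
\]
The function $v$ vanishes for $r\ge r_2$ and is independent of $x$ for $r\le r_1$. Near $\Gamma$, the function $w$ is a smooth function of $r^2/r_1^2$ vanishing at $0$. So $\hat g$ is smooth. On $\{r\le2\delta\}$ we have
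\begin{equation}\label{E:sizes}
0\le w\le C\delta^3,\qquad \frac wr\le\frac{C\delta^3}\rho,\qquad |w'|\le C\Big(\frac{\delta^7}\rho+\delta^2\Big),\qquad |v'|\le\frac{C\delta^4}\rho,
\end{equation}
and $|\partial_x^i\partial_t^l\hat g|\le C\rho^{-i}$ for $i+l\le2$. To check these for $r\le r_1$, rescale $x$ by $r_1$. Since $0\le v\le-k^{-1}\log\lambda$ and $q=O(r)$, properties (1) and (2) hold.

\subsection{The scalar curvature estimate}
Suppose for a moment that $\lambda$ is constant. With $\nu=e^{-v}\sqrt{1-w}$, the level sets of $r$ in $\hat g$ have unit normal $\nu\partial_r$. Their principal curvatures are $\nu(1/r+v')$, with multiplicity $k$, and $-k\nu v'$. Their scalar curvature is $k(k-1)e^{-2v}/r^2$. Then \eqref{E:gauss} gives
\begin{equation}\label{E:model}
\Scal_{\hat g}=ke^{-2v}\Big((k-1)\frac w{r^2}+\frac{w'}r-(k+1)(1-w)(v')^2\Big).
\end{equation}
On $\{r\le\delta\}$ we have $w'/r=\delta^7/\rho^2+\delta^2/\rho$ and $(v')^2\le C\delta^8/\rho^2$. So the right side of \eqref{E:model} is at least $C^{-1}(\delta^7/\rho^2+\delta^2/\rho)$ there.

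Now let $\lambda$ be arbitrary. In the coordinates $(t,x)$, scalar curvature is a sum of terms linear in $\partial^2g$ or quadratic in $\partial g$, with coefficients smooth in $g$. We consider three regions.

On $\{r\le r_2\}$, every term containing a $t$-derivative is $O(1/\rho)$. So is the change caused by adding $q$. Hence
\[
\Scal_{g_\delta}\ge C^{-1}\delta^7/\rho^2-C/\rho .
\]
This tends to $+\infty$ uniformly, because $\rho\le2\delta e^{-N/3}$.

On $\{r_2\le r\le\delta\}$ we have $v=0$, and $p=\hat g-g_0$ satisfies $|\partial^ip|\le C\delta^3r^{-i}$ for $i\le2$. Therefore
\begin{multline*}
|\Scal_{g_0+p+q}-\Scal_{g_0+p}-\Scal_{g_0+q}|\\
\le C\big(|q||\partial^2p|+|q||\partial p|^2+|\partial p|+|p|\big)\le C\delta^3/r .
\end{multline*}
Since $\Scal_{g_0+p}\ge C^{-1}\delta^2/r$, we get $\Scal_{g_\delta}\ge\Scal_g$.

On $\{\delta\le r\le2\delta\}$ we have $\|g_\delta-g\|_{C^2}\le C\delta$. This proves (3).

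\subsection{The area estimate}
Let $V_\delta$ be nonzero stationary integral varifolds in $(M,g_\delta)$ with bounded masses, along a sequence $\delta\to0$. To prove (4), it suffices to show that a subsequence of their masses converges to the mass of a nonzero stationary integral varifold in $(M,g)$.

Let $S$ be a tangent hyperplane at a point with $0<r\le 2r_*$. Let $n_r,n_\theta,n_t$ be the $\hat g$-lengths of the radial, angular and $t$ components of its $\hat g$-unit normal, and put
\[
\alpha=n_r^2+n_t^2=1-n_\theta^2 .
\]
If a vector field satisfies $|Y|+r|\partial Y|=O(1)$, then $L_Yq=O(1)$ and $L_Y\hat g=O(1/r)$. Since $q=O(r)$, it follows that
\begin{equation}\label{E:div}
\dv^{g_\delta}_SY=\tfrac12\tr_S^{\hat g}L_Y\hat g+O(1).
\end{equation}
Write $\hat g=\hat g_x+\hat g_t$, where $\hat g_t=e^{-2kv}dt^2$. The key identity is
\begin{equation}\label{E:trace}
\tr^{\hat g}_S(\hat g_x-k\hat g_t)=(k+1-n_r^2-n_\theta^2)-k(1-n_t^2)=(k+1)n_t^2 .
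\end{equation}

\emph{Step 1: radial variations.}
For $0<s\le r_*$ let $\varphi=r/\sqrt{r^2+s^2}$, and take the smooth field $Y=\eta(r/r_*)\varphi\,\partial_r$. On $\{r\le r_*\}$, equations \eqref{E:div} and \eqref{E:trace} give
\begin{align*}
\dv^{g_\delta}_SY&=\Big(\varphi'+\frac{\varphi w'}{2(1-w)}\Big)(1-n_r^2)+\frac\varphi r(k-n_\theta^2)+(k+1)\varphi v'n_t^2+O(1)\\
&\ge\varphi'(1-n_r^2)+\frac{\varphi\alpha}{2r}-C,
\end{align*}
uniformly in $s$. Here we used $w'\ge-C$, $k-n_\theta^2\ge\alpha\ge n_t^2$ and $|rv'|\le C\delta^4$. On $\{r\ge r_*\}$ the divergence is bounded.

On $\{r\le s\}$, both $\varphi'$ and $\varphi/2r$ are at least $1/3s$, and $(1-n_r^2)+\alpha\ge1$. Thus $\dv_SY\ge1/3s-C$ there, including on $\Gamma$ by continuity. Stationarity now gives the first inequality below, and letting $s\to0$ gives the second:
\begin{equation}\label{E:growth}
\|V_\delta\|(\{r\le s\})\le Cs\,\|V_\delta\|(M),\qquad \int_{\{r\le r_*\}}\frac\alpha r\,dV_\delta\le C\|V_\delta\|(M).
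\end{equation}
Summing the first inequality over dyadic shells between $r_1$ and $2\delta$, we obtain
\begin{equation}\label{E:dyadic}
\int_{\{r\le2\delta\}}\rho^{-1}\,dV_\delta\le CN\|V_\delta\|(M).
\end{equation}

\emph{Step 2: arbitrary variations.}
Fix a smooth vector field $Y$ on $M$, and let constants now depend also on $Y$ and on the mass bound. At a point of $\{0<r\le2\delta\}$, let $y\in\R^{k+1}$ be the $x$-component of $Y$. Then $L_Y\hat g=\partial_y\hat g+O(1)$, and
\[
\partial_y\hat g=2(\partial_yv)(\hat g_x-k\hat g_t)+e^{2v}\partial_y\Big(\frac w{1-w}\Big)dr^2+\frac{2e^{2v}w}{1-w}\,dr\cdot\partial_y(dr).
\]
The one-form $\partial_y(dr)$ is purely angular and of size $O(1/r)$. So the last tensor is trace free, and its trace over $S$ is $O(n_rw/r)$. By \eqref{E:sizes}, \eqref{E:div} and \eqref{E:trace},
\[
|\dv^{g_\delta}_SY|\le C\Big(1+\frac{\delta^4\alpha}r+\frac{\delta^7}\rho+\frac{\delta^3\sqrt\alpha}\rho\Big).
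\]
Integrate using \eqref{E:growth}, \eqref{E:dyadic} and the Cauchy--Schwarz inequality:
\begin{equation}\label{E:flux}
\int_{\{r\le2\delta\}}|\dv^{g_\delta}_SY|\,dV_\delta\le C\big(\delta+\delta^4+\delta^7N+\delta^3\sqrt N\big)\le C\delta .
\end{equation}

\emph{Step 3: the limit.}
The restrictions of $V_\delta$ to $\{r>2\delta\}$ subconverge to a varifold $V$ in $(M,g)$. By \eqref{E:growth}, $V$ has no mass on $\Gamma$ and $\|V_\delta\|(M)\to\|V\|(M)$. So $V$ is integral, by compactness in $M\setminus\Gamma$. By \eqref{E:flux}, it is stationary in all of $M$.

Finally, \eqref{E:growth} shows that the support of $V_\delta$ is not contained in $\{r\le s_0\}$, for a fixed small $s_0$. So $V\ne0$ by monotonicity. This completes the proof of Theorem \ref{T:draw}.\qed

\subsection{Shortening many curves}

\begin{cor}\label{C:draw}
Let $f$ be a $1$-Lipschitz map from $(M,g)$ to a metric space, and suppose $f\circ\gamma$ has speed at most $\lambda$. For every $\e>0$ there are an $\e$-modification $g'$ of $g$ and a smooth degree one map $\Phi:M\to M$, moving points a $g$-distance at most $\e$, such that:
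\begin{enumerate}
\item $f\circ\Phi$ is $1$-Lipschitz on $(M,g')$;
\item $d_{g'}\le d_g+\e$;
\item the $g'$-length element of $\Gamma$ is at most $(1+\e)\lambda\,dt$.
\end{enumerate}
\end{cor}
\begin{proof}
On $\{r\le2\delta\}$ we have $f\circ\Phi_\delta=f(\gamma(t))$, and elsewhere $g_\delta=g$. By Theorem \ref{T:draw}(2), $f\circ\Phi_\delta$ is therefore $(1+o(1))$-Lipschitz for $g_\delta$. Applying $(*)$ to a fine finite net and using $g_\delta\le Cg$, we get $d_{g_\delta}\le d_g+o(1)$ uniformly. Take $\Phi=\Phi_\delta$ and $g'=(1+\e')^2g_\delta$, choosing first $\e'$ and then $\delta$ small.
\end{proof}

For a smooth map $f$, let $\ell_f(x,y)$ be the infimum of the lengths of $f\circ c$ over smooth curves $c$ from $x$ to $y$.

\begin{prop}\label{P:short}
Let $f$ be a smooth $1$-Lipschitz map from $(M,g)$ to a Riemannian manifold or to a finite dimensional normed space. For every $\e>0$ there are $g'$ and $\Phi$ as in Corollary \ref{C:draw} such that $f\circ\Phi$ is $1$-Lipschitz on $(M,g')$ and $d_{g'}\le\ell_f+\e$.
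\end{prop}
\begin{proof}
Join each pair of points of a fine finite net by a curve which nearly realizes $\ell_f$. Perturb these curves in $C^1$ to disjoint embedded arcs, and extend the arcs to a link. Choose a smooth $\lambda:\Gamma\to(0,1]$ which is at least the speed of $f\circ\gamma$ and uniformly close to it. Apply Corollary \ref{C:draw} with a very small parameter. Items (2) and (3), together with $\ell_f\le d_g$, give the distance estimate.
\end{proof}

\begin{cor}\label{C:short}
Let $h\le g$ be Riemannian metrics on $M$. For every $\e>0$ there is an $\e$-modification $g'$ of $g$ with $|d_{g'}-d_h|\le\e$ and $d_\Fm((M,g'),(M,h))\le\e$.
\end{cor}
\begin{proof}
Apply Proposition \ref{P:short}, with parameter $\e'$, to the identity map $(M,g)\to(M,h)$. This gives
\[
d_h(\Phi x,\Phi y)\le d_{g'}(x,y)\le d_h(x,y)+\e'\le d_h(\Phi x,\Phi y)+3\e'.
\]
Embed $(M,d_h)$ isometrically in a Banach space and apply Lemma \ref{L:flat} with $F=\Phi$ and $K=M$.
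\end{proof}

\section{Constructing manifolds with wells and threads}\label{S:wells}

\subsection{Wells along a link}
The following is a version of the Gromov--Lawson construction \cite{GL} which keeps track of $\Am$.

\begin{prop}\label{P:well}
Let $\Gamma$ be a link in $(M,g)$ and let $D>0$. For small $\delta$ there is a smooth function $w:(0,2\delta)\to[0,1)$ with compact support such that
\[
\int_0^{2\delta}(1-w)^{-1/2}dr=D
\]
and the metric $g^\delta=(1-w)^{-1}dr^2+g_r$, extended by $g$, has the following properties. The $g^\delta$-volume of $\{r\le2\delta\}$ tends to $0$. If $m\ge4$, then $g^\delta$ is an $o(1)$-modification of $g$.
\end{prop}
\begin{proof}
Let $G$ be a smooth concave nondecreasing function with $G(y)=y$ for $y\le\frac12$ and $G(y)=1$ for $y\ge2$. Then $yG'\le G$. Put
\[
w=\sigma\,\xi(r)\,\eta(r/\delta)\,G\big(\delta^3(\delta/r)^{1/(2k)}\big),\qquad 0\le\sigma<1 .
\]
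Here $\xi$ is a nondecreasing cutoff which vanishes near $0$ and reaches the value $1$ so early that $w=\sigma$ on some interval. The integral in the statement equals $2\delta$ for $\sigma=0$ and diverges as $\sigma\to1$, so we may choose $\sigma$ to make it $D$. The volume of the tube is then at most $CD\delta^k$.

Now let $k\ge2$. By \eqref{E:gauss},
\[
\Scal_{g^\delta}=\Scal_g+w(\Scal_{g_r}-\Scal_g)+w'H .
\]
By \eqref{E:tube}, $\Scal_{g_r}-\Scal_g\ge r^{-2}$ and $0<H\le2k/r$ for small $r$. On $\{r\le\delta\}$ we have $w'\ge-w/(2kr)$, so $\Scal_{g^\delta}\ge\Scal_g$. On $\{\delta\le r\le2\delta\}$ we have $|w'|\le C\delta^2$, so $\Scal_{g^\delta}\ge\Scal_g-C\delta$.

It remains to estimate $\Am$. Extend $A$ by zero in the radial direction. After decreasing $r_*$, every hyperplane $S$ in $\{0<r\le r_*\}$ satisfies
\[
\tr_SA\ge(k-1)/r-C\ge1/2r,
\]
whether the trace is taken in $g$ or in $g^\delta$. If $n_r$ is the radial component of the unit normal of $S$, then the smooth field $Y=r\sqrt{1-w}\,\partial_r$ has
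\[
\dv_S^{g^\delta}Y=\sqrt{1-w}\,\big(1-n_r^2+r\tr_SA\big)>0 .
\]
The divergence is also positive on $\Gamma$. So no nonzero stationary varifold of $g^\delta$ is supported in $\{r<r_*\}$.

Let $V_\delta$ be nonzero stationary integral varifolds of $g^\delta$ with bounded masses. They subconverge in $M\setminus\Gamma$ to a stationary integral varifold $V$ of $g$, with $\|V\|(M\setminus\Gamma)\le\liminf\|V_\delta\|(M)$. By monotonicity, $V\neq0$.

Test $V$ with $\psi(r)\partial_r$, where $\psi$ vanishes near $0$, increases to $1$ on $(0,r_*/2]$, and has a fixed cutoff on $[r_*/2,r_*]$. On $\{r\le r_*/2\}$ the divergence is at least $\psi/2r$. Letting $\psi\uparrow1$ there shows that $\int r^{-1}d\|V\|<\infty$. Cutting off an arbitrary vector field in $\{r\le s\}$ changes its first variation by at most $C\int_{\{r\le s\}}r^{-1}d\|V\|$, which tends to $0$ with $s$. Hence $V$ is stationary in $M$, and $\liminf\Am(g^\delta)\ge\Am(g)$.
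\end{proof}

\subsection{Threads at the bottom of the wells}

\begin{prop}\label{P:thread}
Let $f$ be a smooth $1$-Lipschitz map from $(M,g)$ to a finite dimensional normed space $E$, and let $B=\diam f(M)$. For every $\e>0$ there is a metric $g'$ on $M$ with
\[
d_\Fm\big((M,g'),\langle f_\#[M]\rangle\big)\le\e,\qquad \diam(M,g')\le3B+1 .
\]
If $m\ge4$, then $g'$ may be taken to be an $\e$-modification of $g$.
\end{prop}
\begin{proof}
It suffices to obtain errors $C\e$ for small $\e$, with $C$ depending only on $(M,g)$ and $B$.

Choose a link $\Gamma$ with two marked points $a_i,b_i$ on its $i$-th circle, such that for all $x,y\in M$ some $i$ has $d_g(x,a_i)<\e$ and $d_g(y,b_i)<\e$. Arrange that both arcs from $a_i$ to $b_i$ are longer than $d_g(a_i,b_i)$. Then there is a smooth map $c:\Gamma\to E$ of speed at most $1$ which takes each of these arcs monotonically onto the straight segment from $f(a_i)$ to $f(b_i)$. Note that $\|c-f\|\le B$ on $\Gamma$. Fix $s<\min\{\e,r_*\}$ so that $K=\{r\ge s\}$ has $\Vol_g(M\setminus K)<\e$.

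Take the metric $g^\delta$ of Proposition \ref{P:well}. There is a smooth function $\beta(r)\in[0,1]$, monotone in $r$, equal to $1$ near $\Gamma$ and supported in $\{r<2\delta\}$, with $|d\beta|_{g^\delta}\le2/D$. Define a smooth map $F:M\to E$ by
\[
F=\begin{cases}(1-\beta)f(\gamma(t))+\beta\,c(\gamma(t))&\text{on }\{r\le2\delta\},\\ f\circ\Phi_\delta&\text{on }\{r\ge2\delta\}.\end{cases}
\]
Its Lipschitz constant for $g^\delta$ is at most $1+2B/D+o(1)$. Taking $D$ large and then $\delta$ small, we make $F$ a $1$-Lipschitz map for $g_1=(1+\e)^2g^\delta$. On $\{r\le2\delta\}$, both $F$ and $f\circ\Phi_\delta$ have rank at most $2<m$. Therefore $F_\#[M]=f_\#[M]$.

Let $x,y\in K$ and choose $i$ as above. Let $a_i'\in\partial K$ lie on a normal geodesic from $a_i$. By $(*)$, for small $\delta$ we can join $x$ to $a_i'$ by a curve of $g$-length at most $3\e$ in $\{r\ge\sqrt\delta\}$, where $F=f$. Since $c(a_i)=f(a_i)$, the image under $F$ of the normal geodesic from $a_i'$ to $a_i$ has length at most $s$. Now follow $\Gamma$ to $b_i$ and return to $y$ in the same way. This shows that
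\[
\ell_F(x,y)\le\|F(x)-F(y)\|+10\e\qquad\text{for }x,y\in K .
\]
Every other point is joined radially to $K$ by a curve whose image has length at most $B+s$. So $\ell_F\le3B+12\e$ on all of $M$.

Apply Proposition \ref{P:short} to $g_1$ and $F$ to obtain $g'$ and $\Phi$. The diameter bound follows. The map $F\circ\Phi$ is $1$-Lipschitz for $g'$, lies within $\e$ of $F$, and pushes $[M]$ to $f_\#[M]$. Also $\Vol_{g'}(M)\le C$ and $\Vol_{g'}(M\setminus K)\le C\e$. Lemma \ref{L:flat} gives the estimate on $d_\Fm$. When $m\ge4$, each of the steps from $g$ to $g^\delta$ to $g_1$ to $g'$ is a $C\e$-modification.
\end{proof}

\section{Intrinsic flat convergence}\label{S:conv}

\subsection{Cycles are close to images of spheres}

\begin{lem}\label{L:cycle}
Let $M_\infty=(X,d,T)$ have $\partial T=0$, and let $\e>0$. There is a smooth map $f$ from $\Sp^m$ to a finite dimensional normed space with $d_\Fm(M_\infty,\langle f_\#[\Sp^m]\rangle)<\e$. If $X$ is bounded, we may arrange that $\diam f(\Sp^m)\le2\diam X+2$.
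\end{lem}
\begin{proof}
If $T=0$, take $f$ constant. Otherwise embed the separable space $\bar X$ isometrically in $C[0,1]$, with $0\in X$. The radial retraction onto a large ball is $2$-Lipschitz, so it changes $T$ by a current of small mass. We may thus assume that $T$ has bounded support.

Let $L_n$ be piecewise linear interpolation at the points $i/n$. These operators have finite rank and norm one, and they converge pointwise to the identity. By \eqref{E:homotopy} and dominated convergence, $L_{n\#}T\to T$ in the flat distance.

Each $L_{n\#}T$ is a compactly supported integral cycle in a finite dimensional space, hence a classical integral current \cite[Theorem 11.1]{AK}. By the deformation theorem \cite{FF}, it is close in the flat distance to an integral cellular cycle $P$ of a fine cubical grid, with nearby support.

Let $Y$ be the $m$-skeleton of a large cube of this grid containing $P$. It is $(m-1)$-connected, and $H_m(Y)$ is its group of cellular $m$-cycles. By the Hurewicz theorem and simplicial approximation, there is a Lipschitz map $f:\Sp^m\to Y$ with $f_\#[\Sp^m]=P$. If $X$ is bounded, compose $f$ with the radial retraction onto the ball of radius $\diam X+1$, which contains the support of $P$. Finally, mollify $f$ and use \eqref{E:homotopy} once more.
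\end{proof}

\subsection{Proof of Theorem \ref{T:main}}
We have already noted that $\partial T=0$ is necessary. Suppose $\partial T=0$ and fix $j$. The map $f$ of Lemma \ref{L:cycle}, with $\e=1/j$, is $1$-Lipschitz for a large round metric. So Proposition \ref{P:thread} gives a metric $h$ on $\Sp^m$ with $d_\Fm((\Sp^m,h),M_\infty)\le2/j$. If $X$ is bounded, then $\diam(h)\le6\diam X+7$.

Choose a round metric $g\ge h$ so large that $\Am(g)\ge j+1$. Apply Corollary \ref{C:short} with $\e<\min\{1/j,\Scal_g\}$. The resulting metric $g_j$ has $\Scal>0$, $\MinA\ge j$ and diameter at most $\diam(h)+1$. It lies within distance $3/j$ of $M_\infty$.\qed

\subsection{Proof of Theorem \ref{T:sphere} for $m\ge4$}
Apply Proposition \ref{P:thread} with $\e=1/j$ to the unit round metric and the inclusion $f:\Sp^m\to\E^{m+1}$. Here $B=2$ and $\langle f_\#[\Sp^m]\rangle=\Sp^m_\E$, a space of mass $\Vol(\Sp^m)$.\qed

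\section{Limits in dimension three}\label{S:three}

\subsection{Proof of Theorem \ref{T:three}(a)}
We start from the two spheres joined by a thin tunnel in the appendix of \cite{SW}. On $[0,2\pi+1]$, let $\varphi$ equal $\sin r$ on $[0,\pi]$, zero on $[\pi,\pi+1]$, and $\sin(r-\pi-1)$ afterwards. Choose smooth $\varphi_j\ge\varphi$ converging uniformly to $\varphi$, positive in the interior, and equal to $\varphi$ within distance $1$ of the endpoints.

The metrics $h_j=dr^2+\varphi_j^2g_{\Sp^2}$ on $\Sp^3$ are all bounded above by a single round metric $g$. We take $g$ so large that $\Vol(g)>2\Vol(\Sp^3)$. The natural map from $(\Sp^3,h_j)$ to two unit spheres joined by a unit segment is $1$-Lipschitz and changes distances by $o(1)$. By Lemma \ref{L:flat}, the $h_j$ converge to the disconnected space $M_\infty$ consisting of the two spheres.

By Corollary \ref{C:short}, there are $o(1)$-modifications $g_j$ of $g$ with bounded diameters and the same limit. They satisfy \eqref{E:class}, and $\Vol(g_j)\to\Vol(g)>\mass(M_\infty)$. Any limit of a subsequence is at distance zero from $M_\infty$, so by lower semicontinuity it has mass at most $\mass(M_\infty)$.\qed

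\subsection{Proof of Theorem \ref{T:three}(b)}
We build an infinite horn whose cross sections become thin while staying long. Drawstrings along its two edges will meet a shortcut which recedes to infinity.

\emph{Step 1: the horn.}
For $\tau\ge0$, consider the smooth metrics on $\Sp^2$
\[
h_\tau=dx^2+b^2d\theta^2,\qquad b=F(\sin x),\qquad F(y)=y\big(1+(e^\tau-1)y^2\big)^{-1/4},
\]
where $0\le x\le\pi$. The metric $h_0$ is round. Differentiation shows that $F''\le0$ and $yF'/F\ge\frac12$. So the Gauss curvature $-b_{xx}/b$ is at least $\frac12$. Moreover
\[
b\le e^{-\tau/4},\qquad \partial_\tau\log b=-\frac u4,\qquad u=\frac{e^\tau\sin^2x}{\cos^2x+e^\tau\sin^2x}\in[0,1],
\]
and $\partial_\tau u=u(1-u)$. Consider metrics of the form
\begin{equation}\label{E:horn}
ds^2+\ell(s)^2h_{\tau(s)},\qquad 0<\ell\le2,
\end{equation}
in which the first two derivatives of $\log\ell$ and of $\tau$ are $O(c)$. By \eqref{E:gauss}, they have $\Scal\ge\frac14-O(c)$. Fix $c>0$ small enough that this is positive for the choices below. The slices have mean curvature $H=2\ell'/\ell-\tau'u/4$.

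On $s\ge0$, take $\ell=1+e^{-cs}$. Take $\tau$ nondecreasing, with $\tau=0$ on $[0,1]$ and $\tau'=c$ on $[2,\infty)$. Close the end $s=0$ with a rotationally symmetric ball of positive scalar curvature, by bending $\ell$ to a concave function. We obtain a complete metric $G$ of finite volume on $\mathcal H\cong\R^3$.

For large $n$, define a metric $G_n$ on $\Sp^3$ of the form \eqref{E:horn}, equal to $G$ on $\{s\le n\}$, as follows. On $[n,n+1]$, lower $\ell'/\ell$ to $-c$. Keeping $\ell'/\ell=-c$, bring $\tau$ back to zero with $|\tau'|\le c$; here $H\le-c$. Then bend $\ell$ to a decreasing concave function ending in a round cap. This last piece has positive scalar curvature and bounded length, and it ends at a tip $s=s_*$.

Thus $\Scal_{G_n}>0$, $H<0$ on $\{0<s<s_*\}$, and $\Vol_{G_n}\{s>n\}\to0$. The support of a stationary varifold cannot touch a strictly mean convex hypersurface from inside \cite{Wh}. So every nonzero stationary integral varifold of $G_n$ meets the fixed region $\{s\le0\}$. By monotonicity, $\Am(G_n)\ge2A_0$ for some $A_0>0$ independent of $n$.

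\emph{Step 2: the limit space.}
Let $y_1,y_2\in\Sp^2$ be the poles $x=0$ and $x=\pi$. Let $y_3,y_4,\dots$ be distinct further points, dense in a meridian. The rays
\[
R_i=\{(s,y_i):s\ge i+3\}
\]
form a locally finite family in $\mathcal H$. Define $d_0(a,b)$ as the infimum of the total $G$-lengths of finite chains of curves from $a$ to $b$, where jumps between points of the same ray are free. Define $d$ in the same way, but also allow jumps between $R_1$ and $R_2$ at cost $2$.

The function $\min\{x,s\}$, extended by zero to $\{s\le0\}$, is $1$-Lipschitz and constant on each ray. Hence $d_0(R_1,R_2)\ge\pi$.

Let $\bar X$ be the completion of the metric quotient of $(\mathcal H,d)$, with projection $\Pi:\mathcal H\to\bar X$. It is compact, because for each $\e>0$, finitely many rays are $\e$-dense in $\{s\ge s_0\}$ when $s_0$ is large.

The points $p=\Pi(R_1)$ and $q=\Pi(R_2)$ have $d(p,q)=2$. The distances $d$ and $d_0$ agree wherever $d<2$. So no point lies at distance less than $\pi/2$ from both $p$ and $q$. Since $\pi/2>1$, the space $\bar X$ is not a length space.

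Off the rays, $\Pi$ is injective and a local isometry onto an open dense set. Thus $T=\Pi_\#[\mathcal H]$ has support $\bar X$ and mass $\Vol(G)$. It is an integral cycle, because the areas of the slices tend to zero. Our limit space is $\langle T\rangle$, and we regard $\bar X$ as a subset of $\ell^\infty$.

\emph{Step 3: convergence.}
Fix $\e>0$ and choose $K=\{s\le s_1\}$ with $\Vol_G(\mathcal H\setminus K)<\e$. Take a finite $\e$-net of $K$, and for each pair of its points take a chain realizing $d$ to within $\e$. Choose a noninteger $s_2>s_1+6$ so that all these chains lie in $\{s<s_2\}$. Then choose $n>s_2+\diam\bar X+\pi$ with $\Vol_{G_n}\{s>n\}<\e$.

In $(\Sp^3,G_n)$, consider the arcs
\[
P=\{(s,y_1):4\le s\le s_*\},\qquad Q=\{(s,y_2):5\le s\le s_Q\}.
\]
Their distance is at least $\pi$ when $s_Q=s_2$, and it tends to zero as $s_Q\to s_*$. Choose $s_Q>s_2$ so that it equals $2$.

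Define $f=\Pi$ on $\{s\le s_2\}$, $f=p$ on $P$, and $f=q$ on $Q$. This map is $1$-Lipschitz for $d_{G_n}$. Indeed, $\dist(P,Q)=d(p,q)$, and a curve starting in $\{s\le s_2\}$ either stays in $\{s\le n\}$ or is longer than $\diam\bar X$. Extend $f$ to a $1$-Lipschitz map $\Sp^3\to\ell^\infty$. The currents $f_\#[\Sp^3]$ and $T$ differ by a current of mass at most $3\e$.

The map $f$ is constant on each of the finitely many disjoint arcs $P$, $Q$ and $R_i\cap\{s\le s_2\}$, $i\ge3$. Extend these arcs to a link. Choose $\lambda$ equal to $1$ off the arcs, and with very small integral over them. Apply Corollary \ref{C:draw} with a very small parameter to get $g'$ and $\Phi$.

Each free jump in our finitely many chains can now be made along a very short arc. Each jump of cost $2$ can be made along $P$, a shortest segment from $P$ to $Q$, and $Q$. Hence
\[
d_{g'}(a,b)\le\|f\Phi(a)-f\Phi(b)\|+C\e\qquad\text{for }a,b\in K,
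\]
with $C$ universal. Every point with $s\ge4$ is within $G_n$-distance $2\pi$ of $P$, so $\diam(g')$ is bounded independently of $\e$. Also
\[
\Scal_{g'}>0,\qquad \Am(g')\ge A_0,\qquad \Vol_{g'}(\Sp^3\setminus K)\le3\e,\qquad |\Vol(g')-\mass(T)|\le3\e .
\]
By Lemma \ref{L:flat}, $d_\Fm((\Sp^3,g'),\langle T\rangle)=O(\e)$. Let $\e\to0$.\qed

\subsection{Proof of Theorem \ref{T:geodesic}}
Embed the $M_j$ and $\bar X$ in one complete space in which $[M_j]\to T$ weakly, and let $V=\mass(T)$. The mass of open sets is lower semicontinuous and $\Vol(M_j)\to V$. Hence
\begin{equation}\label{E:tight}
\Vol\{z\in M_j:\dist(z,\bar X)\ge s\}\to0\qquad\text{for each }s>0 .
\end{equation}

\emph{Step 1: an isoperimetric inequality.}
We claim that if $\Omega_j\subset M_j$ satisfy $\Vol(\Omega_j)\to v$ and $\Per(\Omega_j)\to a<\infty$, along any subsequence, then
\begin{equation}\label{E:isoj}
a\ge c\min\{v,V-v\}^{2/3}.
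\end{equation}
By \eqref{E:tight} and the coarea formula, there are $s_j\to0$ such that the sets $U_j=M_j\cap\{\dist(\cdot,\bar X)<s_j\}$ satisfy $\Vol(M_j\setminus U_j)\to0$ and $\Per(U_j)\to0$. All the $U_j$ lie in one compact set. By the compactness and closure theorems \cite[Theorems 5.2 and 8.5]{AK}, the currents $[\Omega_j\cap U_j]$ subconverge to an integral current $S$ in $\bar X$.

Lower semicontinuity gives $\mass(S)\le v$, $\mass(T-S)\le V-v$ and $\mass(\partial S)\le a$. The first two are equalities, by the triangle inequality. So \eqref{E:iso} yields \eqref{E:isoj}.

\emph{Step 2: enclosing a disappearing midpoint.}
Since $\bar X$ is compact, it suffices to find a midpoint for any $p\ne q$ in $\bar X$. Choose $p_j,q_j\in M_j$ converging to $p,q$, and let $z_j$ be the midpoint of a minimizing geodesic between them. If $\liminf\dist(z_j,\bar X)=0$, we are done. Suppose instead that $\dist(z_j,\bar X)\ge4r>0$ for large $j$. Then $\Vol B(z_j,3r)\to0$ by \eqref{E:tight}.

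We enclose $z_j$ in a $\mu$-bubble in the sense of \cite{Gr19}. Choose a smooth $\rho_j$ within $r/10$ of $d(z_j,\cdot)$, with $|\nabla\rho_j|\le2$ and with $r$ a regular value. By the coarea formula, some $\Omega_j^0=\{\rho_j<r_j\}$ with $r_j\in[2r,5r/2]$ has $\Per(\Omega_j^0)\to0$. Fix $\Lambda>0$ and then $v_0\in(0,V/2)$ with
\[
\mu:=\tfrac34\Lambda^2-\tfrac\kappa2\ge(2\pi/r)^2,\qquad (\Lambda+3/r)\,v_0^{1/3}<c .
\]
On $\{\rho_j>r\}$ let $h=\Lambda+3/(\rho_j-r)$. Then $\frac34h^2-|\nabla h|\ge\frac34\Lambda^2$.

Choose $\varsigma=\varsigma_j\in(0,r/2)$ so small that $\dv(\nabla\rho_j/|\nabla\rho_j|)<h$ on $\{r<\rho_j\le r+2\varsigma\}$. Let $\Omega_j$ minimize
\[
\Per(\Omega)-\int(1_\Omega-1_{\Omega_j^0})\,h
\]
among sets $\Omega\supset\{\rho_j<r+\varsigma\}$ with $\Vol(\Omega\setminus\Omega_j^0)\le v_0$. By the divergence theorem, adding $\{\rho_j<r+2\varsigma\}$ to $\Omega$ does not increase this functional. So we may assume that $\Omega_j$ contains that set. Comparison with $\Omega_j^0$ gives
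\[
\Per(\Omega_j)\le\Per(\Omega_j^0)+(\Lambda+3/r)\Vol(\Omega_j\setminus\Omega^0_j).
\]
By \eqref{E:isoj}, any subsequential limit $v\le v_0$ of $\Vol(\Omega_j)$ satisfies $cv^{2/3}\le(\Lambda+3/r)v$, so $v=0$. Therefore $\Vol(\Omega_j)\to0$ and $\Per(\Omega_j)\to0$, and neither constraint is active for large $j$.

It follows that $\partial\Omega_j$ is smooth, has mean curvature $h$, and is stable. Let $\Sigma$ be one of its components, with Gauss curvature $K_\Sigma$. The second variation formula and the Gauss equation give, for all functions $\phi$,
\[
\int_\Sigma|\nabla\phi|^2+K_\Sigma\phi^2\ge\int_\Sigma\big(\tfrac12\Scal+\tfrac34h^2-|\nabla h|\big)\phi^2\ge\mu\int_\Sigma\phi^2 .
\]
A closed connected surface with $\lambda_1(-\Delta+K_\Sigma)\ge\mu>0$ has diameter at most $2\pi/\sqrt\mu$; see \cite{SY} and \cite{CL}. So $\diam\Sigma\le r$. Also $d(z_j,\Sigma)\ge0.9r$.

\emph{Step 3: a shorter path.}
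For large $j$, each $\Sigma$ has area less than $A_0$. It is therefore null homologous, since otherwise an area minimizer in its homology class would be a closed minimal surface of area less than $A_0$. So each $\Sigma$ separates $M_j$.

Consequently, the complement of the component of $\Omega_j$ containing $z_j$ is a disjoint union of regions, each bounded by a single $\Sigma$. Their total volume tends to $V$, and any union of them has perimeter $o(1)$. By \eqref{E:isoj}, for large $j$ no such union has volume in $[V/3,2V/3]$. So the largest region $W_j$ has volume at least $V/3$, and \eqref{E:isoj} then gives $\Vol(W_j)\to V$.

The volume of $B(p_j,r/10)$ is bounded below, because $p$ lies in the support of $T$. So this ball meets $W_j$. Travel inside it from $W_j$ to $p_j$, and then along the geodesic to $z_j$. This path crosses $\partial W_j$ at a point $a_j$. Since $d(p_j,z_j)\geq r$ and $d(a_j,z_j)\ge0.9r$, we have
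\[
d(p_j,a_j)\le d(p_j,z_j)-0.9r .
\]
In the same way there is $b_j\in\partial W_j$ with $d(q_j,b_j)\le d(q_j,z_j)-0.9r$. But $d(a_j,b_j)\le r$, so $d(p_j,q_j)\le d(p_j,q_j)-0.8r$. This contradiction proves the theorem.\qed

\subsection{Proof of Theorem \ref{T:sphere} for $m=3$}
The space $\Sp^3_\E$ is biLipschitz to the round sphere. So an integral $3$-current in it has the form $S=\theta\,[\Sp^3]$, with $\theta$ an integer valued function of bounded variation. The identity $\mass(S)+\mass(T-S)=\mass(T)$ forces $|\theta|+|1-\theta|=1$ almost everywhere, so $\theta$ is an indicator function. Then \eqref{E:iso} follows from the isoperimetric inequality on $\Sp^3$. Since $\Sp^3_\E$ is compact and not geodesic, Theorem \ref{T:geodesic} completes the proof.\qed

\begin{thebibliography}{PTW}
\bibitem[Al]{Al} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972).
\bibitem[AK]{AK} L. Ambrosio and B. Kirchheim, \emph{Currents in metric spaces}, Acta Math. 185 (2000).
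\bibitem[BKS]{BKS} J. Basilio, D. Kazaras and C. Sormani, \emph{An intrinsic flat limit of Riemannian manifolds with no geodesics}, arXiv:1810.12378.
\bibitem[CL]{CL} O. Chodosh and C. Li, \emph{Generalized soap bubbles and the topology of manifolds with positive scalar curvature}, Ann. of Math. 199 (2024).
\bibitem[FF]{FF} H. Federer and W. Fleming, \emph{Normal and integral currents}, Ann. of Math. 72 (1960).
\bibitem[FO]{FO} S. Ferry and B. Okun, \emph{Approximating topological metrics by Riemannian metrics}, Proc. Amer. Math. Soc. 123 (1995).
\bibitem[Gr1]{Gr14} M. Gromov, \emph{Plateau--Stein manifolds}, Cent. Eur. J. Math. 12 (2014).
\bibitem[Gr2]{Gr19} M. Gromov, \emph{Four lectures on scalar curvature}, arXiv:1908.10612.
\bibitem[GL]{GL} M. Gromov and H. B. Lawson, \emph{The classification of simply connected manifolds of positive scalar curvature}, Ann. of Math. 111 (1980).
\bibitem[KX1]{KX1} D. Kazaras and K. Xu, \emph{Drawstrings and flexibility in the Geroch conjecture}, arXiv:2309.03756.
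\bibitem[KX2]{KX2} D. Kazaras and K. Xu, \emph{Codimension 2 drawstrings with scalar curvature lower bounds}, arXiv:2501.09149.
\bibitem[KS]{KS} J. Krandel and P. Sweeney Jr., \emph{A smooth intrinsic flat limit with negative curvature}, arXiv:2406.15332.
\bibitem[LNN]{LNN} M.-C. Lee, A. Naber and R. Neumayer, \emph{$d_p$-convergence and $\epsilon$-regularity theorems for entropy and scalar curvature lower bounds}, Geom. Topol. 27 (2023).
\bibitem[LT]{LT} M.-C. Lee and P. Topping, \emph{Metric limits of manifolds with positive scalar curvature}, arXiv:2203.01223.
\bibitem[MY]{MY} L. Mazurowski and X. Yao, \emph{Scalar curvature under weak limits of manifolds}, arXiv:2605.03136.
\bibitem[PTW]{PTW} J. Park, W. Tian and C. Wang, \emph{A compactness theorem for rotationally symmetric Riemannian manifolds with positive scalar curvature}, Pure Appl. Math. Q. 14 (2018).
\bibitem[SY]{SY} R. Schoen and S.-T. Yau, \emph{The existence of a black hole due to condensation of matter}, Comm. Math. Phys. 90 (1983).
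\bibitem[So]{So} C. Sormani et al., \emph{Conjectures on convergence and scalar curvature}, arXiv:2103.10093.
\bibitem[STW]{STW} C. Sormani, with W. Tian and C. Wang, \emph{Limits of sequences of manifolds with nonnegative scalar curvature and other hypotheses}, Oberwolfach report, arXiv:2404.17121.
\bibitem[SW]{SW} C. Sormani and S. Wenger, \emph{The intrinsic flat distance between Riemannian manifolds and other integral current spaces}, J. Differential Geom. 87 (2011).
\bibitem[Sw]{Sw} P. Sweeney Jr., \emph{Examples for scalar sphere stability}, arXiv:2301.01292.
\bibitem[We]{We} S. Wenger, \emph{Isoperimetric inequalities of Euclidean type in metric spaces}, Geom. Funct. Anal. 15 (2005).
\bibitem[Wh]{Wh} B. White, \emph{The maximum principle for minimal varieties of arbitrary codimension}, Comm. Anal. Geom. 18 (2010).
\end{thebibliography}

\end{document}
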